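\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{maina}{Theorem A}
\newtheorem*{mainb}{Theorem B}
\newtheorem*{mainc}{Theorem C}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\UNil}{UNil}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbb{S}}

\begin{document}

\title{Nielsen realization for groups of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalized Nielsen problem asks whether a finite group $G$ of outer automorphisms of the fundamental group of a closed aspherical manifold is induced by a topological action. Block and Weinberger gave a counterexample with centreless fundamental group and $G$ of order $2$, by means of an obstruction which vanishes when $G$ has odd order.

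We show that realization also fails for groups of odd order. In the smallest of our examples the manifold has dimension $6$, its fundamental group is hyperbolic and $G$ has order $21$.

These examples are pseudo-free, meaning that an action could only have isolated singular points. We solve the pseudo-free problem for all groups of odd order, for orientable manifolds of dimension at least $6$ with hyperbolic fundamental group. An action exists if and only if each non-trivial finite subgroup of the associated extension lies in just one maximal finite subgroup. The same criterion applies to all orientation-preserving finite groups when the dimension is divisible by $4$. Both the examples and the criterion come from constructions of Poincar\'e duality complexes with highly connected universal cover.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Let $M$ be a closed aspherical topological $d$-manifold with fundamental group $\pi$. A finite subgroup $G$ of $\Out(\pi)$ is \emph{realized} if it is induced by an action of $G$ on $M$. Kerckhoff \cite{Ke} proved that every $G$ is realized when $M$ is a hyperbolic surface.

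Raymond and Scott \cite{RS} found counterexamples in higher dimensions, in which the outer action does not come from any extension of groups. This cannot happen when $\pi$ has trivial centre, for the preimage $\Gamma$ of $G$ in $\Aut(\pi)$ is then an extension
\[
1\longrightarrow\pi\longrightarrow\Gamma\longrightarrow G\longrightarrow1 .
\]
In this case $G$ is realized if and only if the action of $\pi$ on $\widetilde M$ extends to $\Gamma$. Block and Weinberger \cite{BW} showed that it need not extend when $G=\Z/2$. Their obstruction lies in Cappell's $\UNil$ groups and depends on $2$-torsion in $\Gamma$. This left the problem for groups of odd order.

The positive results closest to ours concern actions with isolated singular points. Call $G$ \emph{pseudo-free} if every non-trivial element of finite order in $\Gamma$ has finite centralizer, and consider the condition
\begin{itemize}
\item[(M)] every non-trivial finite subgroup of $\Gamma$ lies in exactly one maximal finite subgroup.
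\end{itemize}
L\"uck \cite{Lu} constructed a Poincar\'e pair modelling the free part of the desired action, assuming (M) and a homological condition, (H). Davis and L\"uck \cite{DL} then obtained actions when $\pi$ is hyperbolic and $G$ is cyclic of odd order, subject to (H). Hilman, Kirstein and Kremer \cite{HKK} removed (H) for groups of odd prime order.

We show that neither (H) nor the restriction to cyclic groups is needed.

\begin{maina}
Let $M$ be a closed orientable aspherical manifold of dimension $d\ge6$ with hyperbolic fundamental group $\pi$, and let $G$ be a pseudo-free finite subgroup of $\Out(\pi)$. Suppose either that $G$ has odd order, or that $4$ divides $d$ and $G$ acts trivially on $H_d(M;\Z)$. Then $G$ is realized if and only if $\Gamma$ satisfies \emph{(M)}.
\end{maina}

Condition (M) is automatic when $G$ is abelian and pseudo-free. Our main result is that it can fail in general, and so the Nielsen problem for groups of odd order has a negative answer.

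\begin{mainb}
Let $q<p$ be odd primes, let $G$ be a group of odd order with a non-abelian subgroup of order $pq$, and let $d$ be a positive multiple of $2q$. There is a closed orientable aspherical $d$-manifold $M$, with hyperbolic fundamental group $\pi$, such that $G$ embeds in $\Out(\pi)$ as a pseudo-free subgroup which is not realized. The extension $\Gamma$ does not act properly and cocompactly on any contractible manifold without boundary.
\end{mainb}

We know of no earlier counterexample with $G$ of odd order and $\pi$ centreless. The two theorems determine which groups of odd order give pseudo-free counterexamples.

\begin{mainc}
The following are equivalent for a group $G$ of odd order.
\begin{enumerate}
\item Whenever $M$ is a closed orientable aspherical manifold of dimension at least $6$ with hyperbolic fundamental group $\pi$, every pseudo-free subgroup of $\Out(\pi)$ isomorphic to $G$ is realized.
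\item Every subgroup of $G$ whose order is a product of two primes is abelian.
\end{enumerate}
\end{mainc}

Our starting point is the work of Bleile, Bokor and Hillman \cite{BBH}. Extending a theorem of Turaev \cite{Tu}, they showed that the existence of a $PD_n$-complex with given fundamental group and $(n-2)$-connected universal cover is decided in the stable module category. They also observed that removing isolated fixed points from an aspherical manifold leads to such complexes. For Theorem A we reverse that process and build the complement of the fixed points from the group.

For Theorem B we use the fact that the stable category treats different primes separately. Two finite groups which share a subgroup may therefore generate an infinite group and still satisfy Turaev's condition. Hillman's $PD_3$-complex with fundamental group $S_3*_{\Z/2}S_3$ \cite{Hi} is the prototype. We construct analogues with torsion of odd order, show that they are manifolds, and place them inside virtual Poincar\'e duality groups by relative hyperbolization. The use of hyperbolization for such a purpose follows \cite{BW}.

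Section \ref{section:notation} fixes notation and states the results on Poincar\'e duality complexes which we use.

Section \ref{section:necessity} shows that (M) is necessary.

Sections \ref{section:pairs} and \ref{section:sufficiency} construct a Poincar\'e pair from (M) and replace it by a manifold, proving Theorem A.

Section \ref{section:virtuallyfree} constructs the manifolds with virtually free fundamental group, and Section \ref{section:examples} uses them to prove Theorems B and C.

Section \ref{section:questions} describes the smallest example and the cases which we leave open.

\section{Background and Notation}\label{section:notation}

Manifolds and actions are topological unless stated otherwise. All Poincar\'e duality complexes and pairs are oriented and finitely dominated. Homology has integer coefficients when none are shown.

Let $H$ be a group, with augmentation ideal $I_H\subset\Z H$. Duals of left $\Z H$-modules are made into left modules by $h\mapsto h^{-1}$. A chain complex is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projective modules; it then has a class in $\widetilde K_0(\Z H)$. We write $B[j]$ for the module $B$ placed in degree $j$. The group of homomorphisms $A\to B$, modulo those which factor through a projective module, is denoted by $[A,B]$. An isomorphism in the resulting category is a \emph{stable equivalence}.

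Fix $n\ge3$, and suppose that $H$ has a classifying space with one vertex and finite skeleta. Let $P_*$ be the cellular chain complex of its universal cover, let $P^*$ be the dual complex, and put
\[
A_H=\coker(P^{n-2}\to P^{n-1}).
\]
The \emph{Turaev map} $\nu_H\colon H_n(H)\to[A_H,I_H]$ sends the class of a cycle $1\otimes c$ to the class of $[\varphi]\mapsto\overline{\varphi(\partial c)}$. If the inclusion $i\colon H'\to H$ of a subgroup is induced by the inclusion of a subcomplex, this formula shows that $\nu_H(i_*\mu)$ is the composite
\begin{equation}\label{eq:natural}
A_H\longrightarrow\Ind A_{H'}\xrightarrow{\ \Ind\nu_{H'}(\mu)\ }\Ind I_{H'}\longrightarrow I_H .
\end{equation}

For a $PD_n$-complex $Y$, let $\mu_Y\in H_n(\pi_1Y)$ be the image of the fundamental class. We use three theorems on $PD_n$-complexes with $(n-2)$-connected universal cover.
\begin{itemize}
\item[(T1)] They are classified up to oriented homotopy equivalence by $(\pi_1Y,\mu_Y)$ \cite{BB}.
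\item[(T2)] If $H$ is as above and $H^j(H;\Z H)=0$ for $1<j<n$, then $(H,\mu)$ arises from such a complex if and only if $\nu_H(\mu)$ is a stable equivalence \cite[Theorem A]{BBH}.
\item[(T3)] A free product decomposition of $\pi_1Y$ is induced by a decomposition of $Y$ as a connected sum of such complexes \cite[Theorem B and its proof]{BBH}.
\end{itemize}

Let $\bL$ be the periodic quadratic $L$-theory spectrum of $\Z$, and let $\bL\langle1\rangle$ be its $1$-connective cover. Ranicki's structure groups $\bS_*$ lie in an exact sequence
\[
\cdots\to H_j(X,\partial X;\bL\langle1\rangle)\to L^h_j(\Z\pi_1X,\Z\pi_1\partial X)\to\bS_j(X,\partial X)\to H_{j-1}(X,\partial X;\bL\langle1\rangle)\to\cdots,
\]
where the fundamental groupoid is used if $\partial X$ is disconnected. A finite Poincar\'e pair of dimension $d\ge6$ is homotopy equivalent to a compact manifold with boundary if and only if its \emph{total surgery obstruction} $s(X,\partial X)\in\bS_d(X,\partial X)$ is zero. The structure set of a closed manifold $N$ of dimension $n\ge5$ is $\bS_{n+1}(N)$. See \cite[\S\S17--18]{Ra}.

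\section{Necessity of the Condition on Finite Subgroups}\label{section:necessity}

\begin{lemma}\label{lem:smith}
Let $\Gamma$ act properly and cocompactly on a contractible manifold $E$ without boundary. Suppose that every non-trivial element of finite order has finite centralizer. Then each non-trivial finite subgroup fixes exactly one point of $E$, and $\Gamma$ satisfies \emph{(M)}.
\end{lemma}

\begin{proof}
Let $g$ have prime order $\ell$, and choose a compact set $K$ with $\Gamma K=E$. If $\gamma K$ meets $E^g$ then $\gamma^{-1}g\gamma$ is one of the finitely many elements with a fixed point in $K$. Since the centralizer of $g$ is finite, there are finitely many such $\gamma$. Hence $E^g$ is compact.

By Smith theory, $E^g$ has the mod $\ell$ \v Cech cohomology of a point \cite[\S III.7]{Bre} and is an orientable mod $\ell$ cohomology manifold \cite[Chapter V]{Bo}. A compact orientable cohomology manifold has non-zero cohomology in its top dimension. Therefore $E^g$ is a point. It follows that no non-trivial element fixes two points.

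Let $H$ be a non-trivial finite subgroup. Each non-trivial Sylow subgroup of $H$ has a central element of prime order, and so fixes a point. An $H$-orbit with non-trivial stabilizer $H_x$ accounts for
\[
[H:H_x](|H_x|-1)\ge|H|/2
\]
non-trivial elements of $H$, and different orbits account for different elements. Thus there is exactly one such orbit. Its stabilizer contains a Sylow subgroup for every prime, and so is $H$.

Every finite subgroup containing $H$ fixes a point, which must be the point fixed by $H$. The stabilizer of this point is therefore the only maximal finite subgroup containing $H$.
\end{proof}

\section{Poincar\'e Pairs with Highly Connected Universal Cover}\label{section:pairs}

In this section $\Gamma$ is finitely presentable and has a normal subgroup $\pi$ of finite index which is an orientable $PD_d$-group, with $d\ge4$. We assume that $\Gamma$ acts trivially on $H_d(\pi)$, that it has torsion, that non-trivial elements of finite order have finite centralizers, and that (M) holds. Put $\Lambda=\Z\Gamma$.

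There are finitely many conjugacy classes of subgroups of prime order \cite[\S IX.13]{Bro}. By (M), there are finitely many conjugacy classes of maximal finite subgroups. Let $F_1,\dots,F_k$ represent them. Each $F_i$ has finite normalizer, and so is its own normalizer. Thus
\[
\Omega=\coprod_i\Gamma/F_i
\]
is the set of maximal finite subgroups. A non-trivial finite subgroup fixes one point of $\Omega$ and acts freely on the rest.

\begin{theorem}\label{thm:pair}
There is a $d$-dimensional Poincar\'e pair $(X,\partial X)$, with $\partial X=\Sigma_1\amalg\dots\amalg\Sigma_k$, such that
\begin{enumerate}
\item $\pi_1X=\Gamma$, and $\Sigma_i\subset X$ induces the inclusion of $F_i$;
\item $\widetilde\Sigma_i\simeq S^{d-1}$;
\item coning off each component of the preimage $\partial\widetilde X$ of $\partial X$ makes $\widetilde X$ contractible.
\end{enumerate}
\end{theorem}

\begin{proof}
We first find the chain complex of $\widetilde X$. Let $\Delta$ be the kernel of the augmentation $\Z\Omega\to\Z$, and put $\mathbf C=\Delta[1]$, so that there is an exact triangle
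\[
\Z\Omega\longrightarrow\Z\longrightarrow\mathbf C .
\]
The module $\Delta$ is free over every finite subgroup. Tensoring it with the chain complex of a finite-dimensional contractible proper $\Gamma$-complex gives a projective resolution of finite length. As $\Z$ and $\Z\Omega$ are of type $FP_\infty$, so is $\Delta$. Hence $\mathbf C$ is perfect.

Write $(-)^\vee$ for $R\Hom_\Lambda(-,\Lambda)$. Then $\Z^\vee\simeq\Z[-d]$, by the hypotheses on $\pi$, and $(\Z\Omega)^\vee\simeq\Z\Omega$. Thus $\mathbf D=\mathbf C^\vee[d]$ is perfect and lies in an exact triangle
\begin{equation}\label{eq:triangle}
\mathbf D\longrightarrow\Z\xrightarrow{\ \kappa\ }\Z\Omega[d].
\end{equation}
Its only homology modules are $H_0=\Z$ and $H_{d-1}=\Z\Omega$, and its $k$-invariant is $\kappa\in H^d(\Gamma;\Z\Omega)$.

The component $\kappa_i\in H^d(\Gamma;\Z[\Gamma/F_i])$ of $\kappa$ has infinite order. Indeed, rationally it is dual to the non-zero map $\Q[\Gamma/F_i]\to\Q$ of perfect $\Q\Gamma$-complexes, and duality is faithful on perfect complexes.

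\smallskip
We next realize $\mathbf D$, as in \cite[\S4]{BBH}. Let $K$ be the $(d-2)$-skeleton of a classifying space for $\Gamma$ with finite skeleta. The augmentation of $C_*(\widetilde K)$ lifts to $\mathbf D$. The cone of this lift is perfect and has no homology below degree $d-1$. It has no cohomology above degree $d-1$, with any coefficients $B$, because
\[
H^j(\mathbf D;B)\cong H_{d-j}(\mathbf C;B)=0\quad\text{for } j\ge d.
\]
The cone is therefore $Q[d-1]$ for a finitely generated projective module $Q$, and $\mathbf D$ is equivalent to a complex
\[
Q\to C_{d-2}(\widetilde K)\to\dots\to C_0(\widetilde K).
\]
Choose a free resolution $0\to Q_1\to Q_0\to Q\to0$, possibly of infinite rank. By the Hurewicz theorem we may attach $(d-1)$-cells to $K$ corresponding to a basis of $Q_0$, and then $d$-cells corresponding to a basis of $Q_1$. This gives a complex $X$ with $C_*(\widetilde X)\simeq\mathbf D$. It is finitely dominated \cite{W1}, its universal cover is $(d-2)$-connected, $\pi_{d-1}X=\Z\Omega$, and its first $k$-invariant is $\kappa$.

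\smallskip
To construct the boundary, restrict \eqref{eq:triangle} to $F_i$. Here $\Z\Omega$ is the sum of a free module and the copy of $\Z$ generated by the fixed point, while $\mathbf D$ has trivial Tate cohomology. Hence $\kappa$ restricts to a class in $H^d(F_i;\Z)$ which induces periodicity in Tate cohomology. (Crisp \cite{Cr} makes a similar comparison for groups acting on trees.) There is a $PD_{d-1}$-complex $\Sigma_i$ with fundamental group $F_i$, universal cover homotopy equivalent to $S^{d-1}$, and this class as $k$-invariant \cite[\S4]{W2}.

Since the $k$-invariants correspond, there is a map from $\Sigma_i$ to the $(d-1)$-type of $X$ which induces the inclusions $F_i\to\Gamma$ and $\Z\to\Z\Omega$. It lifts to $X$, because $\Sigma_i$ has no cohomology above degree $d-1$. We replace these lifts by inclusions. Then $H_{d-1}(\partial\widetilde X)\to H_{d-1}(\widetilde X)$ is the identity of $\Z\Omega$. This proves (3), and shows that the classifying map
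\begin{equation}\label{eq:classify}
(X,\partial X)\longrightarrow(B\Gamma,\textstyle\coprod_iBF_i)
\end{equation}
induces an equivalence $C_*(\widetilde X,\partial\widetilde X)\simeq\mathbf C$.

\smallskip
It remains to prove duality. As $\mathbf C$ is perfect, $H_d(X,\partial X)\cong H^0(\mathbf D;\Z)\cong\Z$. Let $[X]$ correspond to the map $\mathbf D\to\Z$ in \eqref{eq:triangle}, and write $\partial[X]=\sum m_i[\Sigma_i]$. Cap product with $[X]$ is a map
\[
f\colon\mathbf D\simeq C_*(\widetilde X,\partial\widetilde X)^\vee[d]\longrightarrow C_*(\widetilde X)\simeq\mathbf D .
\]
Its composite with the augmentation is evaluation on $[X]$, so $H_0(f)$ is the identity. Under the isomorphisms
\[
H^0(\partial X;\Lambda)\cong H^1(X,\partial X;\Lambda)\quad\text{and}\quad H_{d-1}(\partial X;\Lambda)\cong H_{d-1}(X;\Lambda),
\]
the map $H_{d-1}(f)$ corresponds, up to sign, to cap product with $\partial[X]$. It is therefore multiplication by $\pm m_i$ on the summand $\Z[\Gamma/F_i]$.

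A self-map of $\mathbf D$ respects the $k$-invariant, so $\pm m_i\kappa_i=\kappa_i$. Since $\kappa_i$ has infinite order, $m_i=\pm1$. Thus $f$ is an equivalence and $\partial[X]$ is a fundamental class for $\partial X$.
\end{proof}

In particular, $H_d(B\Gamma,\coprod BF_i)$ maps onto each $H_{d-1}(F_i)$. This is condition (H) of \cite{Lu}.

\section{Sufficiency of the Condition on Finite Subgroups}\label{section:sufficiency}

Now let $M$, $\pi$, $G$ and $\Gamma$ be as in Theorem A, and assume (M). In both cases of the theorem $G$ acts trivially on $H_d(M)$. Let $(X,\partial X)$ be given by Theorem \ref{thm:pair}. If $\Gamma$ is torsion-free we take instead $X=B\Gamma$, which is a finite $PD_d$-complex, with $\partial X$ and $\Omega$ empty.

The group $\Gamma$ is hyperbolic. It therefore has a cocompact classifying space $\underline E\Gamma$ for proper actions \cite{MS}, and it satisfies the Farrell--Jones conjectures in $K$- and $L$-theory \cite{BLR,BL}. Since non-trivial finite subgroups have finite normalizers, every infinite virtually cyclic subgroup is $\Z$ or $D_\infty$. In this situation the conjectures have the following known consequences \cite{DLp,CDK,DL}.
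\begin{itemize}
\item[(K)] The inclusions of the $F_i$ induce an isomorphism $\bigoplus_i\Wh(F_i)\to\Wh(\Gamma)$, and likewise for $\widetilde K_0$ and the negative $K$-groups of the integral group rings.
\item[(L)] The assembly map $H_j^\Gamma(\underline E\Gamma;\bL^{\langle-\infty\rangle})\to L_j^{\langle-\infty\rangle}(\Z\Gamma)$ is injective. Its cokernel $U_j$ is a sum of copies of $\UNil_j(\Z;\Z,\Z)$, indexed by the conjugacy classes of maximal infinite dihedral subgroups.
\end{itemize}
If $G$ has odd order there are no dihedral subgroups. If $4$ divides $d$ then $\UNil_d(\Z;\Z,\Z)=0$; see \cite{CoD}. So $U_d=0$ in either case.

\begin{lemma}\label{lem:finitepair}
The pair $(X,\partial X)$ is homotopy equivalent to a finite pair.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ has torsion. By (M), the singular set $S$ of $\underline E\Gamma$ is the disjoint union of the sets
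\[
\bigcup_{1\ne H\le F}(\underline E\Gamma)^H,
\]
one for each maximal finite subgroup $F$. Each is contractible, as all intersections of the fixed sets in the union are contractible. Hence $\mathbf C\simeq C_*(\underline E\Gamma,S)$, which is a finite complex of finitely generated free modules.

Thus $\mathbf C$ and its dual $\mathbf D$ have class zero in $\widetilde K_0(\Z\Gamma)$, and $X$ is homotopy finite. The finiteness obstructions of the $\Sigma_i$ have sum $[\mathbf D]-[\mathbf C]=0$ in $\widetilde K_0(\Z\Gamma)$. By (K), each of them is zero.
\end{proof}

Let $(\widehat X,\partial\widehat X)$ be the covering pair associated to $\pi$.

\begin{lemma}\label{lem:transfer}
The transfer $\bS_d(X,\partial X)\to\bS_d(\widehat X,\partial\widehat X)$ is injective.
\end{lemma}

\begin{proof}
The space $\underline E\Gamma$ is the homotopy pushout of $E\Gamma\leftarrow\coprod\Gamma\times_{F_i}EF_i\to\Omega$ \cite{LW}, and \eqref{eq:classify} is a homology equivalence. Therefore
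\[
H_j(X,\partial X;\bL)\cong H_j^\Gamma(\underline E\Gamma,\Omega;\bL^{\langle-\infty\rangle}).
\]
By (K) and the Rothenberg sequences, the relative $L$-groups of $\coprod F_i\to\Gamma$ with decorations $h$ and $\langle-\infty\rangle$ agree. So (L) gives exact sequences
\[
0\to H_j(X,\partial X;\bL)\to L_j^h(\Z\pi_1X,\Z\pi_1\partial X)\to U_j\to0 .
\]
Compare these with the sequence for $\bS_*$, using the cofibration $\bL\langle1\rangle\to\bL\to\bL/\bL\langle1\rangle$. We obtain an exact sequence
\[
0\to H_d(X,\partial X;\bL/\bL\langle1\rangle)\to\bS_d(X,\partial X)\to U_d=0 .
\]
The spectrum $\bL/\bL\langle1\rangle$ has no homotopy in positive degrees, and the pair has no homology above degree $d$. Hence
\[
\bS_d(X,\partial X)\cong H_d(X,\partial X;L_0(\Z))\cong\Z.
\]
The same calculation applies to the covering pair, with $\pi$ in place of $\Gamma$ and trivial groups in place of the $F_i$. Assembly commutes with transfer for finite coverings, so the map in question is the transfer in ordinary homology. This sends $[X]$ to $[\widehat X]$.
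\end{proof}

The remaining integer corresponds to Quinn's resolution obstruction; compare its treatment in \cite{BLW,DL}.

\begin{proof}[Proof of Theorem A]
If $G$ is realized then $\Gamma$ acts properly and cocompactly on $\widetilde M$, and (M) holds by Lemma \ref{lem:smith}.

Conversely, assume (M). Attach a $d$-disc to each component of $\partial\widehat X$. The result is a classifying space for $\pi$, and so receives a homotopy equivalence from $M$. This map has degree $\pm1$ and is an isomorphism on fundamental groups. By Hopf's theorem on degree, we may deform it so that the preimage of each disc is a single disc, mapped homeomorphically.

Let $M_0$ be the complement of the interiors of these discs in $M$. The universal covers of $M_0$ and $\widehat X$ have reduced homology only in degree $d-1$, with the boundary spheres as bases. So $(M_0,\partial M_0)\to(\widehat X,\partial\widehat X)$ is a homotopy equivalence, and $s(\widehat X,\partial\widehat X)=0$.

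The total surgery obstruction commutes with transfer, since the quadratic complex defining it for a finite cover is the pullback of the one for the base. Lemmas \ref{lem:finitepair} and \ref{lem:transfer} now show that $(X,\partial X)$ is homotopy equivalent to a compact manifold with boundary, $(W,\partial W)$.

The boundary components of $\widetilde W$ are homotopy spheres, and hence spheres. Coning off each of them gives a contractible manifold $E$, on which $\Gamma$ acts properly and cocompactly. The subgroup $\pi$ acts freely, so $G$ acts on the closed aspherical manifold $E/\pi$ and induces the given outer action. By the Borel conjecture for hyperbolic groups \cite{BL}, there is a homeomorphism $E/\pi\to M$ inducing the identity on $\pi$.
\end{proof}

\section{Manifolds with Virtually Free Fundamental Group}\label{section:virtuallyfree}

Let $q<p$ be odd primes with $q\mid p-1$. Let $F=\Z/p\rtimes C$ be the non-abelian group of order $pq$, where $C=\Z/q$, and put
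\[
\Pi=F_1*_CF_2,
\]
where $F_1$ and $F_2$ are now two copies of $F$. Let $\theta\colon\Pi\to F$ be the identity on each copy. Its kernel is a finitely generated free group. Fix $n$ such that $n+1$ is a positive multiple of $2q$. Then $n$ is odd and $n\ge5$.

\begin{lemma}\label{lem:centralizer}
Every non-trivial element of finite order in $\Pi$ has finite centralizer.
\end{lemma}

\begin{proof}
Such an element has order $p$ or $q$. An element of order $p$ fixes one vertex of the Bass--Serre tree and no edge. Since $C$ acts freely on the non-trivial cosets in $F/C$, an element of order $q$ fixes exactly one edge. The centralizer preserves this vertex or edge, and so is finite.
\end{proof}

We need to keep track of the finiteness obstruction in (T2). Let $h\colon A\to B$ be a stable equivalence of finitely generated $\Z H$-modules. After a finitely generated free module is added to $A$, it extends to a split epimorphism with projective kernel. So its cone is perfect, and has a class $\sigma(h)\in\widetilde K_0(\Z H)$. This class is additive under composition and direct sum, and commutes with induction.

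It also depends only on the class of $h$ in $[A,B]$. For if $h-h'$ factors through $\alpha\colon A\to(\Z H)^m$, then $(h,\alpha)$ and $(h',\alpha)$ differ by an automorphism of $B\oplus(\Z H)^m$.

\begin{lemma}\label{lem:finite}
A $PD_n$-complex $Y$ with $(n-2)$-connected universal cover and fundamental group $H$ is homotopy finite if and only if $\sigma(\nu_H(\mu_Y))=0$.
\end{lemma}

\begin{proof}
A change of classifying space changes $A_H$ by a stable equivalence. Up to a shift, its cone is that of the corresponding map between the truncations $P^0\to\dots\to P^{n-1}$. These are finite free complexes, so $\sigma(\nu_H(\mu_Y))$ is unchanged.

We may thus assume that $Y$ and the classifying space have the same finite $(n-1)$-skeleton. Then $C_*(\widetilde Y)$ is equivalent to a complex $Q\to P_{n-1}\to\dots\to P_0$, with $Q$ finitely generated and projective, and $Y$ is homotopy finite if and only if $[Q]=0$ \cite{W1}. Poincar\'e duality gives a map of short exact sequences from
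\[
0\to A_H\to Q^*\to\Z\to0\qquad\text{to}\qquad0\to I_H\to\Z H\to\Z\to0
\]
which is the identity on $\Z$. On the left it represents $\nu_H(\mu_Y)$, by \cite[Lemma 1]{BBH}. Hence $\sigma(\nu_H(\mu_Y))=-[Q^*]$.
\end{proof}

\begin{prop}\label{prop:complex}
There is a finite $PD_n$-complex $Y$ with fundamental group $\Pi$ and $(n-2)$-connected universal cover.
\end{prop}

\begin{proof}
Petrie \cite{Pe} showed that $F$ acts freely and smoothly on a homotopy $(2q-1)$-sphere. Taking joins, we obtain a finite $PD_n$-complex with fundamental group $F$ and universal cover homotopy equivalent to $S^n$. Its class $\mu_F$ generates $H_n(F)\cong\Z/pq$. Since $C$ is a retract of $F$, we may write
\[
\mu_F=\mu_C+\mu',
\]
where $\mu_C$ generates the summand $H_n(C)$ and $\mu'$ has order $p$. Every generator of $H_n(C)$ is the class of a lens space. By (T2) and Lemma \ref{lem:finite}, both $\nu_F(\mu_F)$ and $h_C=\nu_C(\mu_C)$ are stable equivalences with $\sigma=0$.

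Choose classifying spaces $BC\subset BF$ with one vertex and finite skeleta, and let $B\Pi=BF\cup_{BC}BF$. Let $R_*$ be the chain complex of $(BF,BC)$ with coefficients in $\Z F$. Up to a shift, it is a free resolution of
\[
I'=\ker(\Z[F/C]\to\Z).
\]
Put $A'=\coker(R^{n-2}\to R^{n-1})$. As $H^{n-2}(C;\Z F)=0$, there are exact sequences
\[
0\to A'\to A_F\to\Ind_C^FA_C\to0,\qquad0\to\Ind_C^FI_C\to I_F\to I'\to0 .
\]

The module $I'$ is free over $\Z C$. So the resolution $R_*$ splits over $\Z C$, and $A'$ is projective over $\Z C$. The module $A_C$ is $\Z$-free, whence $\Ext^1_{\Z C}(A_C,A')=0$. Since induction from $C$ to $F$ is both left and right adjoint to restriction, the groups
\[
\Ext^1_{\Z F}(\Ind A_C,A'),\qquad\Ext^1_{\Z F}(I',\Ind I_C),\qquad[\Ind A_C,I'],\qquad[A',\Ind I_C]
\]
all vanish. Thus both sequences split. Fixing splittings, we have
\[
[A_F,I_F]=[\Ind A_C,\Ind I_C]\oplus[A',I'].
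\]

By \eqref{eq:natural}, $\nu_F(\mu_C)=\Ind h_C\oplus0$. The first summand is annihilated by $q$, while $\mu'$ has order $p$. Hence $\nu_F(\mu')=0\oplus h'$ for some $h'\colon A'\to I'$, and
\[
\nu_F(\mu_F)=\Ind h_C\oplus h'.
\]
It follows that $h'$ is a stable equivalence and that $\sigma(h')=0$.

Now induce to $\Pi$. The Mayer--Vietoris sequence of chain complexes shows that $I_\Pi$ is the pushout of the modules $\Ind_{F_i}^\Pi I_F$ under $\Ind_C^\Pi I_C$. The dual sequence, together with $H^{n-2}(C;\Z\Pi)=0$, shows that $A_\Pi$ is the pullback of the modules $\Ind_{F_i}^\Pi A_F$ over $\Ind_C^\Pi A_C$. Our splittings therefore give
\begin{align*}
A_\Pi&=\Ind_C^\Pi A_C\oplus\Ind_{F_1}^\Pi A'\oplus\Ind_{F_2}^\Pi A',\\
I_\Pi&=\Ind_C^\Pi I_C\oplus\Ind_{F_1}^\Pi I'\oplus\Ind_{F_2}^\Pi I'.
\end{align*}
Let $\mu=\mu_C+\mu_1'+\mu_2'\in H_n(\Pi)$, where $\mu_i'$ is the image of $\mu'$ under the inclusion of $F_i$. Applying \eqref{eq:natural} to each term, we find
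\[
\nu_\Pi(\mu)=\Ind_C^\Pi h_C\oplus\Ind_{F_1}^\Pi h'\oplus\Ind_{F_2}^\Pi h'.
\]
This is a stable equivalence with $\sigma=0$. As $\Pi$ is virtually free, $H^j(\Pi;\Z\Pi)=0$ for $j>1$. So (T2) provides $Y$, and Lemma \ref{lem:finite} shows that we may take it to be finite.
\end{proof}

The transfer argument in the next proof is the one used for spherical space forms by Madsen, Thomas and Wall \cite{MTW}.

\begin{theorem}\label{thm:manifold}
The complex $Y$ is homotopy equivalent to a closed PL manifold $N$. The covering space $\widehat N$ associated to $\ker\theta$ is homeomorphic to a connected sum of copies of $S^1\times S^{n-1}$.
\end{theorem}

\begin{proof}
For $\ell=p,q$, let $Y_\ell$ be the covering space associated to the preimage under $\theta$ of a Sylow $\ell$-subgroup of $F$. Its fundamental group is that of a finite graph of groups whose vertex groups have order $1$ or $\ell$. Collapse, one at a time, the edges with non-trivial group which are not loops. No loop with non-trivial group can remain, by Lemma \ref{lem:centralizer}. Hence $\pi_1Y_\ell$ is a free product of cyclic groups. By (T3) and (T1), $Y_\ell$ is homotopy equivalent to a connected sum of lens spaces and copies of $S^1\times S^{n-1}$.

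The obstruction to a PL reduction of the Spivak fibration of $Y$ lies in the generalized cohomology group $[Y,B(\mathrm{G}/\mathrm{PL})]$. It vanishes on $Y_p$ and $Y_q$, which have degrees $q$ and $p$ over $Y$. By transfer it is annihilated by a power of $q$ and by a power of $p$, and so is zero. Thus there is a PL normal map of degree one to $Y$, with surgery obstruction in $L_n^h(\Z\Pi)$.

As $F$ has odd order, $g^2\in C$ implies $g\in C$ for $g\in F$. So the $\UNil$ groups of the amalgam vanish. Since $C$ is a retract of $F$, the map $\widetilde K_0(\Z C)\to\widetilde K_0(\Z F)$ is injective. Cappell's theorem \cite{Ca} then gives an exact sequence
\[
L_n^h(\Z F)^2\longrightarrow L_n^h(\Z\Pi)\longrightarrow L_{n-1}^h(\Z C)\longrightarrow L_{n-1}^h(\Z F)^2 .
\]
The first group is zero, because $n$ and $|F|$ are odd \cite{Ba}. The last map is injective, again because $C$ is a retract. Hence $L_n^h(\Z\Pi)=0$, and surgery produces $N$.

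Put $\Phi=\ker\theta$. Since $\Phi$ is free, $H_n(\Phi)=0$, and (T1) shows that $\widehat N$ is homotopy equivalent to a connected sum of copies of $S^1\times S^{n-1}$. For free groups the Whitehead group vanishes and the assembly map for $\bL$ is an isomorphism \cite{Ca}. Therefore
\[
\bS_{n+1}(\widehat N)\cong H_{n+1}(B\Phi,\widehat N;\bL\langle1\rangle).
\]
This group is zero, since the pair is $(n-1)$-connected and $\pi_j\bL\langle1\rangle=0$ for $j\le1$. So the two manifolds are homeomorphic.
\end{proof}

\section{Construction of the Counterexamples}\label{section:examples}

We use relative strict hyperbolization. The construction combines those of Charney and Davis \cite{ChD} and of Davis, Januszkiewicz and Weinberger \cite{DJW}. See Belegradek \cite{Be}, to whom (3) is due.

\begin{theorem}[\cite{ChD,DJW,Be}]\label{thm:hyp}
Let $Z$ be a compact connected oriented PL manifold with non-empty boundary. There are a compact connected oriented PL manifold $J$ with $\partial J=\partial Z$, and a map $J\to Z$ of degree one which is the identity on the boundary, such that
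\begin{enumerate}
\item the fundamental group of each boundary component injects into $\pi_1J$;
\item the space $\overline J$ obtained by coning off each boundary component of $\widetilde J$ has a complete $\mathrm{CAT}(-1)$ metric invariant under $\pi_1J$;
\item $\pi_1J$ is hyperbolic relative to the fundamental groups of the boundary components.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem B]
Let $F\le G$ be non-abelian of order $pq$. Put $n=d-1$, and let $N$ be given by Theorem \ref{thm:manifold}. Let $Z$ be the interior connected sum of $N\times[0,1]$ with $|G|$ copies of $S^1\times S^n$. Then $\pi_1Z$ is the free product of $\Pi$ with a free group of rank $|G|$, and $\theta$ extends to an epimorphism $\pi_1Z\to G$.

Apply Theorem \ref{thm:hyp} to $Z$, and put $\Gamma=\pi_1J$. A map of degree one is onto on fundamental groups, so we obtain an epimorphism $\Gamma\to G$. Let $\pi$ be its kernel. The group $\Gamma$ is hyperbolic relative to two virtually free subgroups, and so is hyperbolic \cite[Corollary 2.41]{Os}. Hence $\pi$ is hyperbolic too.

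Let $\widehat J$ be the covering space of $J$ associated to $\pi$. Each of its boundary components is a copy of $\widehat N$. By Theorem \ref{thm:manifold}, we may attach to each a boundary connected sum of copies of $S^1\times D^n$. This gives a closed orientable $d$-manifold $M$.

Each attached piece is aspherical and has the same fundamental group as its boundary. Thus $\pi_1M=\pi$, and $\widetilde M$ is obtained from $\widetilde J$ by attaching a contractible space along each boundary component. It follows that $\widetilde M\simeq\overline J$, which is contractible. So $M$ is aspherical.

Let $g\in\Gamma$ be non-trivial and of finite order. Its fixed set in $\overline J$ is non-empty and convex, and consists of cone points. It is therefore a single cone point. The centralizer of $g$ fixes this point, whose stabilizer is isomorphic to $\Pi$. By Lemma \ref{lem:centralizer}, the centralizer is finite.

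The group $\pi$ is torsion-free, hyperbolic and not cyclic, so it has trivial centre. Its centralizer in $\Gamma$ is thus finite, and hence trivial by the previous paragraph. Therefore $G$ embeds in $\Out(\pi)$, its preimage in $\Aut(\pi)$ is $\Gamma$, and $G$ is pseudo-free.

Finally, $\Gamma$ contains $\Pi=F_1*_CF_2$. The finite subgroups $F_1$ and $F_2$ both contain $C$, but they generate an infinite group. So (M) fails. By Lemma \ref{lem:smith}, $\Gamma$ does not act properly and cocompactly on a contractible manifold without boundary. In particular, $G$ is not realized.
\end{proof}

\begin{proof}[Proof of Theorem C]
If (2) fails then so does (1), by Theorem B. Assume (2), and let $\Gamma$ be the extension associated to a pseudo-free embedding of $G$. By Theorem A it suffices to verify (M). Note that every finite subgroup of $\Gamma$ embeds in $G$.

Suppose that $\Gamma$ has a subgroup $V\cong(\Z/\ell)^2$ for some prime $\ell$. The finite subgroups of $\pi\rtimes V$ are abelian, so the centralizer in $\pi\rtimes V$ of a non-trivial one is the only maximal finite subgroup containing it. Thus Theorem \ref{thm:pair} applies to $\pi\rtimes V$. It implies that $V$ has periodic cohomology, which is false.

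Hence each finite subgroup $H$ of $\Gamma$ has cyclic Sylow subgroups, and $H\cong\Z/a\rtimes\Z/b$ with $a$ and $b$ coprime. The subgroups of prime order in $\Z/a$ are normal in $H$. A subgroup of prime order in $\Z/b$ centralizes each of them, by (2). As its order is prime to $a$, it centralizes $\Z/a$, and so is central in $H$. By Sylow's theorem, every subgroup of prime order in $H$ is therefore normal.

Given a non-trivial finite subgroup $H$, choose a subgroup $S\le H$ of prime order. Every finite subgroup containing $H$ normalizes $S$. The normalizer of $S$ is finite, and so it is the only maximal finite subgroup containing $H$.
\end{proof}

\section{Can a Cyclic Group of Odd Order Fail to be Realized?}\label{section:questions}

The smallest case of Theorem B has $G=\Z/7\rtimes\Z/3$ and $d=6$. It comes from a closed $5$-manifold with $3$-connected universal cover and fundamental group
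\[
\langle a,x,y\mid a^3=x^7=y^7=1,\ axa^{-1}=x^2,\ aya^{-1}=y^2\rangle .
\]
By Theorem C, every proper subgroup of $G$ is realized on $M$. If $G$ were realized, then $a$ would preserve the unique fixed points of $x$ and of $y$ in $\widetilde M$. These would both be the unique fixed point of $a$, which would then have infinite stabilizer.

Theorem A leaves out dimensions below $6$ and non-orientable manifolds. For groups of even order it requires that $4$ divide $d$ and that the orientation be preserved; when $d\equiv2\pmod4$ the group $U_d$ need not vanish.

Our obstruction needs a non-abelian finite subgroup, and our positive results need finite centralizers. So neither decides the following question. If $M$ is a closed aspherical manifold of dimension at least $6$ with hyperbolic fundamental group, is every cyclic subgroup of odd order in $\Out(\pi_1M)$ realized?

\end{document}
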